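# Collapse of the self-avoiding walk under a strong finite range attraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a nearest-neighbor self-avoiding walk on $\mathbb Z^d$, $d\ge2$, whose vertices attract each other. Under strong attraction, a walk of size $n$ is expected to collapse to a globule with diameter of order $n^{1/d}$. Rigorous results on collapse have been limited to restricted classes of paths. We treat the unrestricted walk with a square well potential whose range and strength exceed constants depending only on $d$. We show that the diameter is $O(n^{1/d}(\log n)^{d+1})$, and that the logarithm of the partition function has a negative second term of order $n^{(d-1)/d}$. We also prove that the free energy exists for every finite range potential at every temperature, which includes the standard contact model.

*MSC 2020.* Primary: 82B41; Secondary: 60K35, 82D60.

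*Keywords.* Interacting self-avoiding walk, polymer collapse, free energy, switching.

## 1 Introduction

Fix $d\ge2$. A *walk* of size $n\ge2$ is a self-avoiding nearest-neighbor path in $\mathbb Z^d$ with $n$ vertices. A *polygon* is a cycle in the graph $\mathbb Z^d$. We write $R=R(\omega)$ for the vertex set of a walk or polygon $\omega$. Sites in $R$ are *monomers*, and all other sites are *vacancies*. Given an even function $J:\mathbb Z^d\to\mathbb R$ with finite support, let
$$J(A,B):=\sum_{x\in A,\,y\in B}J(x-y),\qquad \mathcal P(A):=J(A,A^c).$$
The *interacting self-avoiding walk* at inverse temperature $\beta$ is the law
$$\mu_n(\omega):=\frac1{Z_n}e^{-\beta\mathcal P(R)}\tag{1.1}$$
on walks of size $n$ from the origin. Since $J(R,R)+\mathcal P(R)$ depends only on $n$, this agrees with the usual weight $e^{\beta J(R,R)}$. Let $Y_n$ be the sum of $e^{-\beta\mathcal P(R)}$ over polygons of size $n$ through the origin.

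Write $\|\cdot\|$ for the supremum norm and $|\cdot|_1$ for the $\ell^1$ norm. The *contact potential* and the *square well of range $L$* are, respectively,
$$J(x)=\frac{1\{|x|_1=1\}}{2d}\qquad\text{and}\qquad J(x)=\frac{1\{0<\|x\|\le L\}}{(2L+1)^d-1}.$$
For $\beta>0$ both are attractive, and (1.1) models a polymer in a poor solvent; see [13, Chapter 6].

Attraction destroys the submultiplicativity of $Z_n$, so even its leading order is in question. The basic result is due to Tesi, Janse van Rensburg, Orlandini and Whittington [19].

**Theorem A.** *Let $J$ be the contact potential on $\mathbb Z^3$. Then $\frac1n\log Y_n$ converges along even $n$ for every $\beta$. If $\beta\le0$, then $\frac1n\log Z_n$ converges to the same limit.*

The same is conjectured for $\beta>0$. The difficulty is that an endpoint may be buried in a dense part of the walk, which prevents concatenation. For weak attraction, the limit was shown to exist by Ueltschi [21], for a class of walks with unbounded steps, and by Hammond and Helmuth [11], for bounded steps and an attraction between parallel edges. To our knowledge, the case of strong attraction has remained open. Our first result settles it.

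**Theorem 1.1** (Free energy). *For every $d\ge2$, every even $J$ with finite support and every $\beta\in\mathbb R$, the limit $f:=\lim_n\frac1n\log Z_n$ exists and equals $\limsup_n\frac1n\log Y_n$.*

Our main results concern large $\beta$. Here the walk is predicted to form a globule with diameter of order $n^{1/d}$. Owczarek, Prellberg and Brak [16] predicted that its surface contributes a term of order $n^{(d-1)/d}$ to $\log Z_n$. Both statements are theorems for the partially directed walk in the plane [6, 14], and a collapse transition is known for the prudent walk [17]. Those proofs rely on the special structure of the allowed paths. We know of no proof of either prediction for the unrestricted walk, in any dimension $d\ge 2$ or for any attractive potential.

**Theorem 1.2** (Surface term). *For every $d\ge2$ there are $L_0$ and $\beta_0$ with the following property. If $J$ is the square well of range $L\ge L_0$ and $\beta\ge\beta_0$, then there are $c',C'>0$ such that for all large $n$,*
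$$fn-C'n^{(d-1)/d}\le\log Z_n\le fn-c'n^{(d-1)/d}.$$

**Theorem 1.3** (Collapse). *Under the assumptions of Theorem 1.2 and for large $n$, the following hold with $\mu_n$-probability at least $1-e^{-c'n^{1/d}}$.*

1. *$R$ is contained in a set of at most $C'n$ sites, of which at most $C'n^{(d-1)/d}$ have a neighbor outside the set.*
2. *$\operatorname{diam}R\le C'n^{1/d}(\log n)^{d+1}$. If $d=2$, then $\operatorname{diam}R\le C'\sqrt n$.*

**Remark 1.4.** We always have $n^{1/d}-1\le\operatorname{diam}R\le n$. The mean square diameter is therefore $n^{2/d+o(1)}$, and the size exponent is exactly $1/d$. At $\beta=0$, submultiplicativity gives $Z_n\ge e^{f(n-1)}$, so the surface term distinguishes the two regimes.

**Remark 1.5.** Theorems 1.2 and 1.3 do not cover the contact potential, and we leave collapse open in that case. Our method of reconnecting strands across a surface costs order $\beta$ per unit area, and it must be paid for by a surface energy of order $\beta L$. We also do not identify the coefficient of the surface term, or prove that $f$ has a singularity in $\beta$.

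The strategy comes from the work of Ding, Fukushima, Sun and Xu [8] on random walk conditioned to survive among Bernoulli obstacles. They control the geometry of the range, although only the leading order of the partition function is known, by switching a configuration to a heavier one. They also replace the range by a locally defined set whose boundary can be counted, and they switch away regions of low density. We follow this plan, with a self-avoidance constraint that has to be restored after each switch.

Several other works are related. Random walks penalized by the boundary of their range, without self-avoidance, are studied in [2, 3]. Weakly self-avoiding walks with attraction are treated in [1, 12], where a phase with exponent $1/d$ appears as a conjecture. Dense self-avoiding walks without attraction are studied in [9]. Our coarse-graining at the scale of the interaction is in the spirit of Peierls arguments for Kac potentials [5, 7].

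Constants $c,C$ depend only on $d$, while $c',C'$ may also depend on $J$ and $\beta$. Their values can change between occurrences. Appendix A lists the main notation.

## 2 Proof Outline

This section states the ingredients and explains how they fit together. We will repeatedly use that $\mathcal P(A)=\mathcal P(A^c)$ and that, for disjoint $A$ and $B$,
$$\mathcal P(A\cup B)=\mathcal P(A)+\mathcal P(B)-2J(A,B).\tag{2.1}$$

### 2.1 Switching and Relinking

Suppose that a map from a family $\mathcal A_1$ to a family $\mathcal A_2$ is at most $M$-to-one and decreases weights by at most a factor $a$. Then
$$\text{weight}(\mathcal A_1)\le Ma\cdot\text{weight}(\mathcal A_2).$$
In [8], such a map changes both the path and the environment. Here the role of the environment is played by pieces of an auxiliary dense polygon, which we insert in place of the walk or next to it.

The next lemma turns the resulting strands into a single polygon. A set of sites is *connected* if it is connected by nearest-neighbor edges.

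**Lemma 2.1** (Relinking). *There is $r_0=r_0(d)$ with the following property. Let $W\subset\mathbb Z^d$ be finite, non-empty and connected, and let $W^+$ be the set of sites within distance $r_0$ of $W$. Let $\omega$ be a finite graph whose components are paths with both ends in $W$. Assume that every edge of $\omega$ with an end in $W^+$ is a lattice edge; elsewhere the graph may be abstract. Then deleting and adding lattice edges inside $W^+$, and discarding isolated vertices, turns $\omega$ into a single cycle that meets $W^+$.*

We will build $W$ from *wires*, which are shortest lattice paths, and from *shells*. The shell $\operatorname{sh}(Q)$ of a box $Q$ is the set of sites within distance one of both $Q$ and $Q^c$. It is connected.

The *trace* of a subgraph of $\mathbb Z^d$ on a set $U$ lists the edges at each site of $U$, including edges that leave $U$. For a trace $X$, let $R(X)\subset U$ be the set of sites that have an edge. For finite $U$ and $T\subset U$, let $\Omega(U,T)$ be the set of traces with no cycle inside $U$, one edge at each site of $T$, and zero or two edges at every other site. Put $\Omega(U):=\Omega(U,\emptyset)$.

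Consider traces without cycles on disjoint sets. Suppose that $W$ contains every monomer that has fewer than two edges inside its own set. To *relink along $W$* means to keep the edges inside the sets and apply Lemma 2.1. The resulting polygon agrees with the input at all sites outside $W^+$. Hence
$$\text{relinking is at most }C^{|W|}\text{-to-one, and changes }R\text{ in at most }C|W|\text{ sites.}\tag{2.2}$$
Changing one site changes $\mathcal P$ by at most $\sum_x|J(x)|$, which is $1$ for the square well.

### 2.2 The Dense Phase

Outside Section 3, $J$ is the square well. Let $\ell:=\lfloor L/2\rfloor$ and partition $\mathbb Z^d$ into cubes of side $\ell$, called *cells*. Distances between cells are measured in the supremum norm of their indices. Cells at distance one are *adjacent*, and connectivity of sets of cells refers to this adjacency.

We identify a set $D$ of cells with its union. We write $\#D$ for its number of cells and $|D|$ for its number of sites. Distinct sites in equal or adjacent cells interact, and sites in cells at distance more than $3$ do not. The non-zero value of $J$ lies between $c\ell^{-d}$ and $C\ell^{-d}$.

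Let $b(D)$ be the number of cells of $D$ adjacent to $D^c$, and let $\operatorname{sh}(D)$ be the union of their shells. Call $D$ *solid* if it is finite and both $D$ and $D^c$ are connected. Note that every component of the complement of a connected set has a connected complement. We use two standard facts.

- **(F1)** If $D$ is solid, then the cells of $D$ adjacent to $D^c$ form a connected set, and so do the cells of $D^c$ adjacent to $D$ [20]. In particular, $\operatorname{sh}(D)$ is connected and $D$ fits in a cube of side $\ell b(D)$.
- **(F2)** If $B$ is a cube of cells and $A\subset B$ has $\#A\le\#B/2$, then at least $c(\#A)^{(d-1)/d}$ cells of $A$ are adjacent to $B\setminus A$ [4].

The parameters are chosen in the following order. First $\epsilon\in(0,\frac12)$ is small in terms of the constants $c,C$, and $\delta:=\epsilon^2$. Then $\ell\ge\delta^{-1}+r_0+2$. Finally $\beta\ge\delta^{-1}$ is large in terms of $d$ and $\epsilon$ only.

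Given $\lambda\in\mathbb R$, define
$$w:=e^{-\beta\mathcal P(R)-\lambda|R|},\qquad \bar w_U:=e^{-\beta\mathcal P(U\setminus R)-\lambda|R|}.$$
We use $w$ for walks, polygons and traces. The weight $\bar w_U$ applies to traces on $U$ and treats the outside of $U$ as full. Let $\Xi(U,T)$ be the sum of $\bar w_U$ over $\Omega(U,T)$, and put $\Xi(U):=\Xi(U,\emptyset)$ and $\hat Z_n:=e^{-\lambda n}Z_n$.

**Proposition 2.2** (Dense phase). *There are $\lambda$ and $p\ge0$ with $|\lambda|\le C/\delta$ such that the following hold. For every finite $U\subset\mathbb Z^d$ and $t\ge0$,*
$$\sum_{X\in\Omega(U)}\bar w_U(X)e^{t|R|}\ge\exp\{(p+t(1-\delta))|U|-\beta\delta\mathcal P(U)\}.\tag{2.3}$$
*For every solid $D$,*
$$\sum_{T\subset D,\ |T|\le2}\Xi(D,T)\le\exp\{p|D|+C\beta\delta\ell^db(D)\}.\tag{2.4}$$

We fix this $\lambda$ from now on. The volume terms in (2.3) and (2.4) agree exactly, and the surface errors carry the small factor $\delta$. This lets us compare different shapes without knowing the entropy of dense walks.

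**Proposition 2.3** (Zero pressure). *We have $p=0$.*

### 2.3 Reduction to the Skin

The liquid cells below take the place of the "truly"-open sites of [8].

**Definition 2.4.** A cell is *dense* if it has at most $\epsilon\ell^d$ vacancies. It is *liquid* if all cells within distance $3$ of it are dense. Let $V$ be the infinite component of the non-liquid cells; the finite components are *bubbles*. Let $\Gamma$ be the set of cells of $V$ that contain a monomer, and put $D:=V^c$ and $G:=D\cup\Gamma$. The *skin* is the set $V$ together with the trace on $V$, and its *mass* is $|R\cap V|$. The skin of a bubble is defined in the same way.

A cell of $D$ adjacent to $V$ is liquid. Consequently,
$$\text{every cell of }V\text{ adjacent to }D\text{ is dense and belongs to }\Gamma.\tag{2.5}$$
In particular $R\subset G$, and every cell of $G$ adjacent to $G^c$ lies in $\Gamma$.

For a finite set $K$ of cells, let $S(K)$ be the set of cells of $G$ within distance $3$ of both $K$ and $K^c$. The next proposition bounds the weight of everything outside $K$.

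**Proposition 2.5** (Cost of the skin). *Fix $K$, $S$ and $m$. Let $\mathcal A$ be a family of walks from the origin, of any sizes, with $S(K)=S$ and $|(R\cap V)\setminus K|=m$. Assume that either $K=\emptyset$, or that for each of these walks $K$ meets $\Gamma$ and $V\cup K$ is connected. Then*
$$\sum_{\omega\in\mathcal A}w(\omega)\le e^{-m+C'\#S}\sum_Xw(X),\tag{2.6}$$
*where $X$ runs over the traces on $K$ of the walks in $\mathcal A$. For $K=\emptyset$, the right-hand side is $e^{-m}$.*

### 2.4 Proof Outline for the Collapse Theorem

The case $K=\emptyset$ gives the upper bound in Theorem 1.2 and shows that the skin has mass $O(n^{(d-1)/d})$. In the plane this bounds the diameter. For $d\ge3$ it still allows long hairs and chains of droplets.

To exclude these, we keep the walk in a set $K$, discard the rest, and return the lost monomers as one compact droplet. The following lemma gives the cost. It also gives the lower bound in Theorem 1.2.

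**Lemma 2.6** (Reassembly). *Let $U$ be finite and let $W$ be finite, non-empty and connected, with $x_1\le\max_{y\in W}y_1$ for all $x\in U$. Let $\mathcal X$ be a family of traces on $U$ without cycles, with degrees at most two and with $n-v$ monomers, where $0\le v\le n$. Suppose that $W$ contains every monomer with fewer than two edges inside $U$. Then*
$$\sum_{X\in\mathcal X}w(X)\le\hat Z_n\exp\{C'(|W|+v^{(d-1)/d})\}.$$

Together with (2.6), this shows that the part of the skin outside $K$ is small, unless the cut along $K$ is expensive or a concentrated droplet lies outside $K$. In either case a modest enlargement of $K$ absorbs a fixed fraction of the remaining skin. After $O(\log n)$ enlargements, little remains.

**Organization of the paper.** Section 3 proves Lemma 2.1 and Theorem 1.1. Section 4 proves Proposition 2.2 and extends it to regions with holes. Section 5 proves Propositions 2.3 and 2.5. Section 6 proves Lemma 2.6 and Theorems 1.2 and 1.3.

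## 3 Relinking and the Free Energy

### 3.1 Proof of Lemma 2.1

Let $\Sigma_\rho:=\{x:|x|_1=\rho\}$ and $B_\rho(z):=\{x:|x-z|_1\le\rho\}$. We first prove Lemma 2.1 from the following statement.

**Lemma 3.1** (One layer). *There are $\rho=\rho(d)\ge2$ and $F\subset\Sigma_\rho$ such that:*

1. *each point of $F$ has at least two neighbors in $\Sigma_{\rho-1}$, and no two points of $F$ have a common neighbor;*
2. *$\Sigma_\rho\setminus F$ can be matched into $\Sigma_{\rho-1}$ along lattice edges.*

**Proof of Lemma 2.1.** Call a vertex of degree one an *end*. Until the last move, the graph will remain a disjoint union of paths.

*Sweeping.* To sweep at $z$, first delete all edges that touch $B_{\rho-1}(z)$. Connect each end in $z+(\Sigma_\rho\setminus F)$ to its match. This creates no cycle, and the sites of $z+\Sigma_{\rho-1}$ now have degree at most one.

Next take the ends in $z+F$ one at a time. Each has two inner neighbors of degree at most one, and at most one of them is the other end of its path. Connect it to an inner neighbor that is not. No cycle is created.

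After the sweep, all ends in $B_\rho(z)$ lie in $B_{\rho-1}(z)$. Degrees outside $B_\rho(z)$ are unchanged.

*Gathering the ends.* Let $Q$ be a cube of radius $10|B_\rho(0)|$ centered at a point of $W$, and delete all edges that touch $Q$. All ends now lie in the connected set $W':=(W\setminus Q)\cup\operatorname{sh}(Q)$. Call the first coordinate the height. Root a spanning tree of $W'$ at the center $z_*$ of the bottom face of $Q$. Sweep at every vertex of the tree, treating children before parents.

If $z'$ is the parent of $z$, then $B_{\rho-1}(z)\subset B_\rho(z')$. So, until the root is swept, every end lies in $B_\rho(z)$ for some unswept $z$. Afterwards all ends lie in $B_\rho(z_*)$. The sites of $Q$ at distance more than $\rho$ from $\operatorname{sh}(Q)$ are still vacant. Measure heights from $z_*$, so that the central part of $Q$ is vacant from height $h:=\rho+1$ upwards.

*Raising the ends.* We use a form of the rotation, or backbite, move [15, 18]. While some end has height less than $h$, let $x$ be a highest such end and put $y:=x+e_1$.

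- If $xy$ is an edge, delete it.
- If $y$ is vacant, add the edge $xy$.
- Otherwise, add $xy$ and delete another edge at $y$. If a cycle has been created, choose the deleted edge on that cycle.

Near $z_*$, vertices at height $h$ arise only from the second move and have a single edge, pointing down. So in the third case $y$ is below height $h$, and it had degree two by the choice of $x$.

Each move replaces $x$ by at most one end. The new end is higher than $x$ and is displaced sideways by at most one. The procedure therefore stops with all ends at height $h$, within sideways distance $3\rho+1$ of $z_*$.

*Joining.* Suppose that there are at least two paths. Among pairs of ends belonging to different paths, choose one at minimal $\ell^1$ distance. Extend all ends up by one step, and join the chosen pair by a wire in the new level. The wire contains no third end. Indeed, such an end would belong to a different path from one of the chosen two, and would be closer to it.

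Repeat until one path is left, and close it in the same way. If no edge is left at all, add a plaquette. These steps use at most $|B_\rho(0)|$ levels, so they take place in the vacant part of $Q$. All changes occur within a bounded distance of $W$, which defines $r_0$. ∎

**Proof of Lemma 3.1.** Fix a prime $q>2d$. Let $F$ consist of the points $x\in\Sigma_\rho$ that have at least two non-zero coordinates and satisfy $\sum_i ix_i\equiv0\pmod q$. Two distinct points with a common neighbor differ by $\pm2e_i$ or by $\pm e_i\pm e_j$ with $i\ne j$. Neither difference preserves the congruence, which proves part 1.

For part 2 we check Hall's condition. If $y\in\Sigma_{\rho-1}$ is obtained from $x\in\Sigma_\rho$ by changing coordinate $i$, give the pair $(x,y)$ weight $|x_i|/\rho$. The total weight at each $x$ is $1$, and the total weight at each $y$ is at most $1+2d/\rho$. Let $A\subset\Sigma_\rho\setminus F$, and let $B$ be its set of neighbors in $\Sigma_{\rho-1}$. Then
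$$|A|\le(1+2d/\rho)|B|-\sigma,\tag{3.1}$$
where $\sigma$ is the total weight of the pairs with $x\notin A$ and $y\in B$.

Put $a:=2d(2q+1)^d$. All but $C$ points of $\Sigma_{\rho-1}$ have two coordinates of modulus at least $a+q$. Let $y\in B$ be such a point, and let $u,u'$ be the outward unit vectors in those two coordinates. For $0\le r<q$, set
$$y^r:=y+r(u-u')\in\Sigma_{\rho-1},\qquad x^r:=y^r+u\in\Sigma_\rho.$$
One of the $x^r$ lies in $F$. Let $r$ be the first index with $x^r\notin A$. Then $y^r\in B$, because either $r=0$ or $y^r$ is a neighbor of $x^{r-1}\in A$.

The pair $(x^r,y^r)$ has weight at least $a/\rho$, and it arises from at most $(2q+1)^d$ points $y$. Hence $\sigma\ge(2d/\rho)(|B|-C)$. By (3.1), $|A|\le|B|+2dC/\rho$. For large $\rho$ this forces $|A|\le|B|$. ∎

### 3.2 Proof of Theorem 1.1

**Lemma 3.2** (Repair). *Consider a closed nearest-neighbor path. Let $W$ be a non-empty set of sites visited by it, containing all sites that are visited more than once. There is a set $W^*\supset W$, determined by $W$, with $|W^*|\le C|W|$, and a polygon that meets $W^*$ and has the same edges as the path at every site outside $W^*$.*

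**Proof of Lemma 3.2.** Start with the $1$-neighborhood of $W$. As long as two components are within distance $2r_0+2$, join them by a wire. This gives connected sets $W_1,\dots,W_r$ of total size at most $C|W|$. Put $W^*:=\bigcup_jW_j^+$.

Regard the path as an abstract cycle in which repeated visits are distinct vertices. For $j=1,\dots,r$ in turn, delete the vertices lying over $W\cap W_j$. What remains is a union of paths with ends in $W_j$, with no repeated site in or next to $W_j^+$. Lemma 2.1 turns it into a cycle. After the last step, no site is repeated. ∎

**Proof of Theorem 1.1.** Let $J$ be supported in $\{\|x\|\le L\}$. We first close two walks with the same endpoint into a polygon, an idea that goes back to Hammersley [10].

Choose $x$ such that the walks of size $n$ ending at $x$ carry weight at least $Z_n/(2n)^d$. Let $\omega,\omega'$ be two of them, and put $t:=\lceil n^{2/3}\rceil$. By averaging, there is $z\in\{0,\dots,t-1\}^d$ such that at most $C'n^2/t^d\le C't$ sites of $\omega$ are within distance $L$ of $\omega'+z$.

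Let $W$ consist of these sites, a wire from $0$ to $z$, and a wire from $x$ to $x+z$. Apply Lemma 3.2 to the closed path formed by $\omega$, $\omega'+z$ and the wires. The resulting polygon has size within $C't$ of $2n$. Its weight is at least $e^{-C't}$ times the product of the weights of $\omega$ and $\omega'$.

The two walks are determined by the polygon, $z$, $W$ and their traces on $W^*$. The last three items can be chosen in at most $n^{C't}$ ways. Therefore
$$Z_n^2\le n^{C't}\max_{|m-2n|\le C't}Y_m,$$
and so $\limsup_n\frac1n\log Z_n\le\limsup_m\frac1m\log Y_m$.

Conversely, fix a large even $m$ and take $N$ polygons of size $m$. Translate them so that a rightmost vertex of each is joined to a leftmost vertex of the next by a straight wire of length $L+1$ in direction $e_1$. They then do not interact. Apply Lemma 3.2 to a closed path that goes once around each polygon and twice along each wire, with $W$ the union of the wires.

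The result has size within $C'N$ of $Nm$. Let $N$ be the least integer with $Nm-C'N\ge n$, and keep $n$ consecutive vertices of the polygon, starting in $W^*$. The discarded steps, the translations, the wires and the traces on $W^*$ can be recorded in at most $m^{C'N}e^{C'm}$ ways. The weight changes by a factor of at most $e^{C'(N+m)}$. Hence $Z_n\ge Y_m^Nm^{-C'N}e^{-C'm}$, and
$$\liminf_{n\to\infty}\frac1n\log Z_n\ge\frac{\log Y_m-C'\log m}{m-C'}.$$
Taking the upper limit in $m$ completes the proof. ∎

## 4 Partition Functions of the Dense Phase

### 4.1 Proof of Proposition 2.2

*The auxiliary polygon.* Let $\Lambda$ be a cube of side $2N$, and let $\Pi_N(\lambda)$ be the sum of $e^{-\beta\mathcal P(R)-\lambda|R|}$ over polygons in $\Lambda$. The cube has a Hamiltonian cycle. So under the normalized weights, the mean size decreases continuously from $|\Lambda|$ to $4$ as $\lambda$ runs through $\mathbb R$.

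Choose $\lambda_N$ such that the mean size is $(1-\delta)|\Lambda|$. Let $\nu_N$ be the corresponding law and $\mathbb E_N$ its expectation. With $H$ denoting Shannon entropy,
$$\log\Pi_N(\lambda_N)=H(\nu_N)-\beta\,\mathbb E_N\mathcal P(R)-\lambda_N(1-\delta)|\Lambda|,\qquad H(\nu_N)\le C|\Lambda|.$$
A Hamiltonian cycle shows that the left-hand side is at least $-\lambda_N|\Lambda|-\beta\mathcal P(\Lambda)$. A plaquette shows that it is at least $-4\lambda_N-4\beta$. It follows that for large $N$,
$$|\lambda_N|\le C/\delta,\qquad\beta\,\mathbb E_N\mathcal P(R)\le C|\Lambda|/\delta.\tag{4.1}$$

Pass to a subsequence along which $\lambda_N\to\lambda$ and $|\Lambda|^{-1}\log\Pi_N(\lambda_N)\to p$. Then $p\ge0$, and also $|\Lambda|^{-1}\log\Pi_N(\lambda)\to p$. All limits in $N$ are taken along this subsequence.

*Proof of (2.3).* Let $X_x$ be the set of edges of the polygon at $x$. Order $\Lambda$ lexicographically and define
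$$g(x):=H(X_x\mid X_y,\ y<x)-\beta\,\mathbb E_N\big[1_{\{x\notin R\}}J(\{x\},R)\big]-\lambda_N\,\nu_N(x\in R).$$
Then $|g|\le C'$, and the chain rule for entropy gives $\sum_{x\in\Lambda}g(x)=(p+o(1))|\Lambda|$.

Let $U'\subset\Lambda$ be a translate of $U$. Conditioning reduces entropy, so the entropy of the trace on $U'$ is at least $\sum_{x\in U'}H(X_x\mid X_y,\ y<x)$. Moreover,
$$\mathcal P(U'\setminus R)\le\sum_{x\in U'\setminus R}\big[J(\{x\},R)+J(\{x\},(U')^c)\big].$$

Choose $U'$ uniformly at random and shift its trace back to $U$. Let $\nu$ be a subsequential limit of the law of this trace. The whole polygon lies in at most $|U|$ translates of $U$, so $\nu$ is supported on $\Omega(U)$. Each site is vacant with $\nu$-probability $\delta$. Averaging the two bounds above and using concavity of entropy, we get
$$H(\nu)+\mathbb E_\nu\log\bar w_U\ge p|U|-\beta\delta\mathcal P(U),\qquad\mathbb E_\nu|R|=(1-\delta)|U|.$$
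Now (2.3) follows from Gibbs' inequality $\log\sum_Xe^{\phi(X)}\ge H(\nu)+\mathbb E_\nu\phi$.

*Proof of (2.4).* Fix $T$ and write $b=b(D)$. By (F1), the translates of $D$ by $\ell b\mathbb Z^d$ are disjoint. Let $\Lambda'$ be the cube obtained by removing $r_0+2$ outer layers from $\Lambda$. Let $M$ be the number of translates contained in $\Lambda'$, so that $M\sim|\Lambda|/(\ell b)^d$. Let $U$ be the rest of $\Lambda'$.

Place a trace from $\Omega(D,T)$ in each translate, and a trace from $\Omega(U)$ in $U$. Let $W$ consist of:

- the shells of the translates of $D$;
- wires joining the translates of $T$ to these shells, and wires joining the shells of neighboring translates;
- $\operatorname{sh}(\Lambda')$, with one wire joining it to the rest.

Then $W$ is connected and $|W|\le CM\ell^{d-1}b+o(|\Lambda|)$. Relinking along $W$ gives a polygon in $\Lambda$.

By (2.1), the union of the inputs has $\mathcal P(R)$ at most the sum of the energies appearing in the weights $\bar w$, plus $\mathcal P(\Lambda')=o(|\Lambda|)$. Since $|\lambda|\le C\beta$, (2.2) yields
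$$\Xi(D,T)^M\,\Xi(U)\le\exp\{p|\Lambda|+C\beta M\ell^{d-1}b+o(|\Lambda|)\}.$$
Apply (2.3) with $t=0$ to $U$, using
$$\mathcal P(U)\le M\mathcal P(D)+\mathcal P(\Lambda')\le CM\ell^db+o(|\Lambda|).$$
Take logarithms, divide by $M$ and let $N\to\infty$. This gives
$$\log\Xi(D,T)\le p|D|+C\beta(\delta\ell^d+\ell^{d-1})b.$$
There are at most $(1+|D|)^2\le e^{C\ell^{d-1}b}$ choices of $T$, and $\ell^{-1}\le\delta$. This proves (2.4). ∎

### 4.2 Regions with Holes

**Lemma 4.1.** *Let $D$ be a finite connected set of cells. Let $\Omega^\circ(D)$ be the set of traces on $D$ of polygons that visit every component of $D^c$. Then*
$$\sum_{X\in\Omega^\circ(D)}\bar w_D(X)\le\exp\{p|D|+C\beta\delta\ell^db(D)\}.$$

**Proof of Lemma 4.1.** Let $U_1,\dots,U_r$ be the finite components of $D^c$, and put $\bar D:=D\cup\bigcup_jU_j$. The sets $U_j$ and $\bar D$ are solid, and $b(\bar D)+\sum_jb(U_j)\le Cb(D)$.

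For each $X\in\Omega^\circ(D)$, fix a polygon as in the definition, and take any $X_j\in\Omega(U_j)$. For $j=1,\dots,r$ in turn, do the following. Delete the edges of the current polygon that touch $U_j$, insert the edges of $X_j$ inside $U_j$, and apply Lemma 2.1 with $W=\operatorname{sh}(U_j)$.

This step changes nothing beyond distance $r_0+1<\ell$ from $U_j$. The polygon therefore still visits the later holes and the complement of $\bar D$. In particular, each deletion does break the current polygon into paths, and the final trace on $\bar D$ belongs to $\Omega(\bar D)$.

That trace agrees with $X,X_1,\dots,X_r$ outside $\bigcup_j\operatorname{sh}(U_j)^+$. By (2.1) and the count behind (2.2),
$$\sum_{X\in\Omega^\circ(D)}\bar w_D(X)\prod_j\Xi(U_j)\le e^{C\beta\ell^{d-1}b(D)}\,\Xi(\bar D).$$
Now apply (2.3) to each $U_j$ and (2.4) to $\bar D$. ∎

## 5 Energy and Entropy of the Skin

### 5.1 Two Estimates

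In the first lemma, $V$ may be the union of the infinite non-liquid component and any family of bubbles. The sets $D$, $\Gamma$, $G$ and $S(K)$ are then defined from this $V$, and (2.5) still holds.

**Lemma 5.1** (Energy). *Let $K$ be a finite set of cells, possibly empty. Put $S:=S(K)$ and $m:=|(R\cap V)\setminus K|$, and let $D_1,D_2,\dots$ be the components of $D\setminus K$. Then*
$$\ell^d\sum_ib(D_i)\le C(m+\ell^d\#S),\tag{5.1}$$
$$\mathcal P(R)\ge\mathcal P(R\cap K)+\sum_i\mathcal P(D_i\setminus R)+c\epsilon m-C\ell^d\#S.\tag{5.2}$$

**Proof of Lemma 5.1.** A boundary cell of $D_i$ is adjacent to $K$ or to $V\setminus K$. In the first case it lies in $S$. In the second case it is adjacent to a dense cell of $V\setminus K$, and there are at most $2m/\ell^d$ such dense cells. This proves (5.1).

For (5.2), write $\mathcal P(R)=J(R^c,R)$ and split the vacancies according to their position.

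*Vacancies in $K$.* They contribute at least $\mathcal P(R\cap K)-J(K^c,R\cap K)$. Monomers in $K$ that interact with $K^c$ lie in cells of $S$. So the subtracted term is at most $\ell^d\#S$.

*Vacancies in $D_i$.* They contribute $\mathcal P(D_i\setminus R)-J(D_i\setminus R,\,R^c\setminus D_i)$. Consider an interacting pair $x\in D_i\setminus R$ and $y\in R^c\setminus D_i$. The pairs with $x$ in a cell of $S$ account for at most $\ell^d\#S$ in total.

For any other pair, a shortest path of cells from $x$ to $y$ avoids $K$. It leaves $D_i$ from a liquid cell adjacent to $V\setminus K$, and both $x$ and $y$ lie in dense cells within distance $3$ of that cell. Each such liquid cell thus accounts for at most $C(\epsilon\ell^d)^2\ell^{-d}$. There are at most $Cm/\ell^d$ of them. So the subtracted terms sum to at most $C\epsilon^2m+\ell^d\#S$.

*Vacancies in $V\setminus K$.* Let $a$ be a cell of $\Gamma\setminus(K\cup S)$, and let $a'$ be a nearest cell that is not dense. It lies within distance $3$ of $a$, hence outside $K$. All cells within distance $3$ of $a'$ are non-liquid, so $a'\in V$.

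Either $a'=a$, or $a'$ is adjacent to a dense cell. In both cases,
$$J(a'\setminus R,R)\ge c\epsilon|R\cap a|.$$
Each $a'$ arises from at most $7^d$ cells $a$. These vacancies therefore contribute at least $c\epsilon(m-\ell^d\#S)$.

Adding the three contributions gives (5.2) when $\epsilon$ is small. ∎

**Lemma 5.2** (Entropy).

1. *If $V$ is the infinite non-liquid component or a single bubble, then $\Gamma$ is connected.*
2. *Polygons in a cube $\Lambda$ have at most $|\Lambda|C^m$ different skins of mass $m$, including skins of bubbles.*
3. *In the setting of Proposition 2.5, the pair formed by $V\setminus K$ and the trace on it takes at most $C^{m+\ell^d\#S}$ values.*

**Proof of Lemma 5.2.** Let $E$ be a component of $V^c$. By (F1) and (2.5), the cells of $V$ adjacent to $E$ form a connected subset of $\Gamma$. Every excursion of $\omega$ into $E$ starts and ends in this subset. Since $\omega$ is connected and visits every cell of $\Gamma$, part 1 follows.

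We prove parts 2 and 3 together, taking $K=\emptyset$ in part 2. Recall that at most $C^u$ connected sets of $u$ cells contain a given cell.

First choose $\Gamma\setminus K$, which has at most $m$ cells.

- If $K\ne\emptyset$, each of its components contains a cell of $S$, by part 1. This gives at most $C^{m+\#S}$ choices.
- For a walk from the origin with $K=\emptyset$, (F1) and (5.1) show that $\Gamma$ meets a fixed coordinate axis within $Cm$ cells of the origin. This gives at most $C^m$ choices.
- For a polygon in $\Lambda$, there are at most $|\Lambda|C^m$ choices.

Next record, for each cell of $(\Gamma\setminus K)\cup S$, which cells within distance one of it belong to $D\setminus K$. By (2.5), this determines the boundary of $D\setminus K$. It therefore determines $D\setminus K$ and $V\setminus K$.

Suppose that $V\setminus K$ does not contain all of $\omega$. Then the trace on $V\setminus K$ is a union of paths, each beginning with an edge that enters from $D\setminus K$ or from a cell of $S$. By (2.5), there are at most $C(m+\ell^d\#S)$ such edges. Choose the starting edges, and then list the steps of the paths together with their stopping points. This can be done in at most $C^{m+\ell^d\#S}$ ways.

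In the remaining case $\omega$ has size $m$, and it is determined by its starting site and its steps. ∎

### 5.2 Proof of Propositions 2.3 and 2.5

**Proof of Proposition 2.3.** Prescribe the skin of a polygon and the skins of some of its bubbles. Let $m$ be their total mass and $D$ the complement of their union.

By (2.5), the polygon visits every component of the complement of each component $D_i$ of $D$. We can therefore apply Lemma 5.1 with $K=\emptyset$, and then sum over the traces on the $D_i$ using Lemma 4.1. The polygons with the prescribed skins have total weight at most
$$\exp\{p|D|-(c\epsilon\beta-C\delta\beta-|\lambda|)m\}\le\exp\{p|D|-c_1\beta m\},\tag{5.3}$$
where $c_1:=c\epsilon/2$. Here we took $\epsilon$ small and then $\beta$ large.

Let $D_0$ be the set of liquid cells, and let $V$ be the infinite non-liquid component. Writing $V'$ for a bubble, we have
$$e^{-p|D_0|}=e^{-p|V^c|}\prod_{V'}e^{p|V'|}=e^{-p|V^c|}\sum_{\mathcal F}\prod_{V'\in\mathcal F}(e^{p|V'|}-1),$$
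where $\mathcal F$ runs over all families of bubbles. Multiply by $w(\omega)$, sum over polygons in $\Lambda$, and apply (5.3) to each $\mathcal F$. A bubble $V'$ whose skin has mass $m$ then carries the factor
$$(1-e^{-p|V'|})e^{-c_1\beta m}\le p|V'|e^{-c_1\beta m}.$$
A bubble contains a dense cell, so $\ell\le2m$. By Lemma 5.2(1), $|V'|\le(\ell m)^d\le(2m^2)^d$. Using Lemma 5.2(2), we obtain for large $\beta$,
$$\sum_\omega w(\omega)e^{-p|D_0|}\le|\Lambda|\exp\Big\{p|\Lambda|\sum_{m\ge1}(2m^2)^dC^me^{-c_1\beta m}\Big\}\le|\Lambda|e^{p\delta|\Lambda|/4}.$$

Since $\nu_N(\omega)\le w(\omega)e^{-p|\Lambda|+o(|\Lambda|)}$, Jensen's inequality gives
$$p\,(|\Lambda|-\mathbb E_N|D_0|)\le p\delta|\Lambda|/4+o(|\Lambda|).\tag{5.4}$$
Each vacancy in a dense cell contributes at least $c$ to $\mathcal P(R)$. Hence $|D_0|\le|R|+C\mathcal P(R)$. By (4.1), for large $\beta$,
$$\mathbb E_N|D_0|\le\Big(1-\delta+\frac C{\delta\beta}\Big)|\Lambda|\le(1-\delta/2)|\Lambda|.$$
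This is compatible with (5.4) only if $p=0$. ∎

**Proof of Proposition 2.5.** Since $V\cup K$ is connected, every component $D_i$ of $D\setminus K$ is solid. Let $X$ be the trace of $\omega$ on $K$, and let $X_i$ be its trace on $D_i$. Then $X_i\in\Omega(D_i,T)$ for some $T$ with $|T|\le2$. By (5.2),
$$w(\omega)\le w(X)\exp\{-(c\epsilon\beta-|\lambda|)m+C'\#S\}\prod_i\bar w_{D_i}(X_i).$$
Fix $X$, the set $V\setminus K$ and the trace on that set. Sum over the $X_i$, using (2.4) with $p=0$ and (5.1). Then sum over $V\setminus K$ and its trace, using Lemma 5.2(3). The result is at most
$$w(X)\exp\{-(c\epsilon\beta-C\delta\beta-|\lambda|-C)m+C'\#S\}.$$
The coefficient of $m$ is at most $-1$ for our choice of parameters. Summing over $X$ gives (2.6). ∎

## 6 Proof of the Surface Term and Collapse Theorems

Throughout this section, $\alpha:=(d-1)/d$.

### 6.1 Proof of Lemma 2.6

**Lemma 6.1** (Droplets). *For every integer $v\ge1$ there is a box $Q$ with sides at most $C'v^{1/d}$ such that the traces in $\Omega(Q)$ with $v\le|R|\le v+C'v^\alpha$ have total $w$-weight at least $e^{-C'v^\alpha}$.*

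**Proof of Lemma 6.1.** Let $Q_0$ be a smallest cube of cells with $|Q_0|\ge2v$, and let $a$ be its side length. By (2.4) and Proposition 2.3, every box of cells in $Q_0$ has $\Xi\le e^{C'a^{d-1}}$.

Apply (2.3) to $Q_0$ with $t=A/a$. Traces with $|R|<|Q_0|/2$ contribute at most $e^{t|Q_0|/2+C'a^{d-1}}$ to the left-hand side. If the constant $A=A(d,L,\beta)$ is large, this is less than half of the right-hand side. So the traces with $|R|\ge v$ have total $\bar w_{Q_0}$-weight at least $e^{-C'a^{d-1}}$.

Given such a trace, add up the layers of cells from left to right until $v$ monomers are reached. This splits $Q_0$ into two boxes $Q$ and $Q'$, where $Q$ has between $v$ and $v+\ell a^{d-1}$ monomers. There are at most $a$ possible splittings.

By (2.1), $\bar w_{Q_0}\le e^{C'a^{d-1}}\bar w_Q\bar w_{Q'}$. Summing over the trace on $Q'$ proves the claim for one choice of $Q$, with $\bar w_Q$ in place of $w$. Finally, $w\ge e^{-\beta\mathcal P(Q)}\bar w_Q$. ∎

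**Proof of Lemma 2.6.** Take the box $Q$ of Lemma 6.1 for a value $v'$ chosen below. Translate it to lie just to the right of a rightmost point of $W$, so that it is disjoint from $U$ and $W\cup\operatorname{sh}(Q)$ is connected.

Relink a trace from $\mathcal X$ and a trace from Lemma 6.1 along $W\cup\operatorname{sh}(Q)$. This changes the number of monomers by at most $C|W|+C'(v')^\alpha$. Let $v'$ be the least integer with
$$v'\ge v+C|W|+C'(v')^\alpha.$$
The resulting polygon then has between $n$ and $n+C'(|W|+v^\alpha)$ vertices.

Keep $n$ consecutive vertices, starting in $(W\cup\operatorname{sh}(Q))^+$, and translate the starting point to the origin. By (2.1) and (2.2), both the multiplicity of this map and its loss of weight are at most $\exp\{C'(|W|+v^\alpha)\}$. Dividing by the total weight of the droplets proves the lemma. ∎

### 6.2 Proof of Theorem 1.2 and the Boundary Estimate

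Apply Lemma 2.6 with $U=\emptyset$, $v=n$ and $W$ a single site. It gives $\hat Z_n\ge e^{-C'n^\alpha}$.

Let $m$ be the mass of the skin of a walk of size $n$. The boundary cells of $G$ lie in $\Gamma$, and $\#\Gamma\le m$. By (F2), applied in a large cube,
$$n\le|G|\le C'm^{1/\alpha}.\tag{6.1}$$
Proposition 2.5 with $K=\emptyset$ therefore gives $\hat Z_n\le2e^{-c'n^\alpha}$. Hence $f=\lambda$, and Theorem 1.2 follows.

The same proposition and the lower bound on $\hat Z_n$ show that, for a suitable $C'$, the event $\mathcal G:=\{m\le C'n^\alpha\}$ satisfies
$$\mu_n(\mathcal G^c)\le e^{-n^\alpha}.$$
On $\mathcal G$, the set $G$ has the properties required in part 1 of Theorem 1.3, by (6.1).

The set $G$ lies in the smallest box containing the connected set $\Gamma$. Thus $\operatorname{diam}R\le\ell m$, which proves part 2 when $d=2$. ∎

### 6.3 Proof of the Diameter Estimate

Choose an integer $s$ of order $n^{1/d}$ such that $\#G\le s^d/2$ on $\mathcal G$. Write $\gamma(A):=\#(\Gamma\cap A)$. On $\mathcal G$, (F2) shows that every cube $B$ of $s^d$ cells satisfies
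$$\#(G\cap B)\le C\min\{\gamma(B)^{1/\alpha},\ s\gamma(B)\}.\tag{6.2}$$

For $0\le t<s$, a *$t$-block* is a cube of cells with index set $(t,\dots,t)+sz+[0,s)^d$, where $z\in\mathbb Z^d$. A *cover* is a union $K$ of $t$-blocks, for a single $t$, that contains the origin and lies within distance $2n$ of it. Let $k$ be its number of blocks, and let $\kappa$ be the number of components of $S=S(K)$. The cost of cutting along $K$ will be measured by
$$\Theta:=\#S+s\kappa+sk.$$

**Lemma 6.2.** *With $\mu_n$-probability at least $1-e^{-c'n^{1/d}}$, the event $\mathcal G$ occurs and every cover $K$ satisfies*
$$\gamma(K^c)\le C'(\Theta+|R\setminus K|^\alpha).\tag{6.3}$$

**Proof of Lemma 6.2.** Fix $K$ and $S$. Let $\mathcal A$ be the family of walks in $\mathcal G$ with $S(K)=S$, with a prescribed endpoint, and with prescribed values $v=|R\setminus K|$ and $m=|(R\cap V)\setminus K|$.

On $\mathcal G$, every block meets $G^c\subset V$, so $V\cup K$ is connected. The block containing the origin also meets $G$, and hence it meets $\Gamma$. Thus Proposition 2.5 applies.

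It remains to bound the total weight of the traces on $K$. Translate the components of $K$, together with their traces, into a row in direction $e_1$. Arrange that a rightmost block of each is followed, after a gap of one block, by a leftmost block of the next. The components do not interact before or after this move, so $w$ is unchanged.

Each component of $S$ lies near exactly one component of $K$, and we translate it along with that component. Let $W$ consist of the translated cells of $S$, their shells, and the following wires:

- one from each component of $S$ to the center of a nearby block of $K$;
- one from each endpoint of the walk that lies in $K$ to the center of its block;
- one between the centers of any two adjacent blocks, and one across each gap;
- one from the center of a rightmost block to its right face.

Each wire has length at most $C's$. So $W$ is connected and $|W|\le C'\Theta$, and Lemma 2.6 applies. Together with (2.6), it gives
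$$\mu_n(\mathcal A)\le\exp\{-m+C'(\Theta+v^\alpha)\}.$$

For given $k$, $\kappa$ and $\#S$, there are at most $n^{C(k+\kappa)}C^{\#S}\le e^{C'\Theta}$ choices of $(K,S)$. There are at most $n^C$ choices of $v$ and the endpoint, and always $\Theta\ge s$. Sum over all data for which $m$ exceeds a large multiple of $\Theta+v^\alpha$. The total is at most $e^{-s}$ for large $n$. Since $\gamma(K^c)\le m$, the lemma follows. ∎

**Proof of Theorem 1.3, part 2.** We work on the event of Lemma 6.2 and first simplify (6.3).

The cells within distance $3$ of both $K$ and $K^c$ form a layer. It is a union of at most $3^dk$ boxes, one for each pair of adjacent blocks on opposite sides. Every neighbor of a cell of $D$ lies in $G$. So a component of $S$ that has no cell of $\Gamma$ is a whole component of the layer. Therefore $\kappa\le\gamma(S)+3^dk$.

Let $B_*$ maximize $\gamma$ among the $t$-blocks outside $K$. By (6.2),
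$$|R\setminus K|\le C'\gamma(B_*)^{1/(d-1)}\gamma(K^c).$$
Substituting into (6.3) and using Young's inequality, we obtain
$$\gamma(K^c)\le C'\big(\#S+s\gamma(S)+sk+\gamma(B_*)\big).\tag{6.4}$$

We now construct increasing unions $K_j$ of $0$-blocks, by a version of Widman's hole-filling iteration [22]. Let $K_0$ be the $0$-block containing the origin. Given $K_j$, let $K_j^{(i)}$ be obtained by adding $i$ layers of $0$-blocks, and put $A_j:=K_j^{(3)}\setminus K_j$.

For each $t$, let $K(t)$ be the union of the $t$-blocks that meet $K_j^{(1)}$. Then $K_j^{(1)}\subset K(t)\subset K_j^{(2)}$, and $S(K(t))\subset G\cap A_j$. A given cell belongs to $S(K(t))$ for at most $7d$ values of $t$. By averaging and (6.2), there is a $t$ for which $S=S(K(t))$ satisfies
$$\#S+s\gamma(S)\le\frac Cs\big(\#(G\cap A_j)+s\gamma(A_j)\big)\le C\gamma(A_j).\tag{6.5}$$

Take the block $B_*$ associated with $K(t)$. Let $K_{j+1}$ be the union of $K_j^{(3)}$ and, if $\gamma(B_*)>0$, the $0$-blocks that meet $B_*$.

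Each step adds one new cube of at most $2^d$ blocks and enlarges the old ones by three layers. So the number $k_j$ of blocks in $K_j$ is at most $C(j+1)^{d+1}$. For $j\le C'\log n$ and large $n$, all the sets $K(t)$ are covers.

Put $u_j:=\gamma(K_j^c)$. Both $A_j$ and $B_*\cap\Gamma$ lie in $K_{j+1}\setminus K_j$. Hence (6.4) and (6.5) give
$$u_{j+1}\le\gamma(K(t)^c)\le C'(u_j-u_{j+1}+sk_{j+1}).$$
With $\theta:=C'/(1+C')<1$, this implies
$$u_{j+1}\le\theta u_j+sk_{j+1}.$$
Since $u_0\le n$, the choice $j=\lceil\log n/\log(1/\theta)\rceil$ gives
$$u_j+sk_j\le C's(\log n)^{d+1}.$$

The set $\Gamma$ is connected, so its projection on each coordinate axis is an interval. This interval has at most $u_j+sk_j$ cells. Since $R$ lies in the smallest box containing $\Gamma$, we conclude that $\operatorname{diam}R\le C'n^{1/d}(\log n)^{d+1}$. ∎

## Appendix A. Index of Notation

| Notation | Defined in |
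|---|---|
| $R$, $J(A,B)$, $\mathcal P$, $\mu_n$, $Z_n$, $Y_n$, $f$ | Section 1 |
| $W^+$, $r_0$, $\operatorname{sh}(Q)$, $\Omega(U,T)$ | Section 2.1 |
| $\ell$, $\epsilon$, $\delta$, $b(D)$, $w$, $\bar w_U$, $\Xi$, $\hat Z_n$, $\lambda$, $p$ | Section 2.2 |
| $V$, $D$, $\Gamma$, $G$, $S(K)$ | Section 2.3 |
| $\Lambda$, $\nu_N$ | Section 4.1 |
| $\alpha$, $\mathcal G$, $s$, $\gamma$, $\Theta$ | Section 6 |
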